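\documentclass[10pt,twoside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\M{{\mathcal M}}
\def\Qc{{\mathcal Q}}
\def\Hc{{\mathcal H}}
\def\Ch{\widehat C}
\def\Ct{\widetilde C}
\def\Ta{T_{\rm abs}}
\def\PT{\Lambda^{(1)}}
\def\Hom{{\rm Hom}}

\begin{document}

\title[Prym--Tyurin bundles and totally geodesic subvarieties]{Prym--Tyurin bundles, reflection groups and totally geodesic subvarieties of moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
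We classify the subvarieties of $\M_{g,m}$ of dimension at least two that are totally geodesic for the Teichm\"uller metric. Up to covering constructions, they are the moduli spaces themselves and exactly four surfaces. Three of the surfaces are those of Eskin, McMullen, Mukamel and Wright. The fourth is new: it lies in $\M_{3,4}$ and is attached to the Weyl group of type $F_4$. As a consequence we obtain all ${\rm GL}_2^+(\R)$-orbit closures, other than closed orbits, in the principal strata of quadratic differentials. The main tool is a computation of the span of the periods of a linear system of $n$-differentials. In rank at least three it gives a classification for every $n\geq 2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Strata of $n$-differentials and their periods}

Fix $n\geq 2$ and put $\rho=e^{2\pi i/n}$. A point of $\M_{g,m}$ is a pair $X=(C,\Sigma)$, where $\Sigma$ is an unordered set of $m$ points on a smooth curve $C$. We consider nonzero $n$-differentials $w$ that are holomorphic outside $\Sigma$ and have poles of order less than $n$. A {\em stratum} is obtained by fixing the orders of $w$ on the set $Z$ formed by $\Sigma$ and the zeros of $w$. We write $\nu$ for the projection of a stratum to $\M_{g,m}$.

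Let $\Ch\to C$ be the canonical cyclic covering, on which $v=w^{1/n}$ is a holomorphic $1$-form. Denote by
$$
\Hc\subset H^1(\Ch,\C),\qquad \Hc_{\rm rel}\subset H^1(\Ch,\widehat Z,\C)
$$
the eigenspaces of the deck group that contain $[v]$. The class $[v]\in\Hc_{\rm rel}$ gives local coordinates on the stratum~\cite{BCGGM}. The holomorphic part $\PT\subset\Hc$ is the fiber of the first {\em Prym--Tyurin bundle} of Korotkin, Sauvaget and Zograf~\cite{KSZ}.

An irreducible algebraic subvariety $M$ of a stratum is {\em linear} if its local branches are open subsets of vector subspaces $T\subset\Hc_{\rm rel}$, see~\cite{Mol}. It is {\em real linear} if $n=2$ and $T$ is defined over $\R$. We denote by $\Ta$ the image of $T$ in $\Hc$. The real linear subvarieties are exactly the ${\rm GL}_2^+(\R)$-orbit closures~\cite{EMM,Fil1}.

The $n$-differentials on a fixed curve carry a second linear structure, given by addition. We are interested in subvarieties that are linear in both senses.

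\begin{definition}
A linear subvariety $M$ is a {\em linear subbundle of rank $p$} if the general fiber of $\nu|_M$ is dense in a $p$-dimensional vector space $W$ of $n$-differentials.
\end{definition}

\subsection{Totally geodesic subvarieties}

An irreducible subvariety $N\subset\M_{g,m}$ is {\em totally geodesic} if an irreducible component of its preimage in Teichm\"uller space contains the Teichm\"uller disc through any two of its points. We use the following criterion from~\cite{MMW,Wri}.

\begin{proposition}\label{crit}
A subvariety $N$ of dimension $p$ is totally geodesic if and only if it is the closure of $\nu(M)$ for a real linear subvariety $M$ of dimension $2p$.
\end{proposition}

Such an $M$ is a linear subbundle of rank $p$, see Lemma~\ref{bound}.

\subsection{Covering constructions}

Let $\varphi:C\to C'$ be a covering branched only over a finite set $\Sigma'$. Let $\Sigma\subset\varphi^{-1}(\Sigma')$ contain all the points of $\varphi^{-1}(\Sigma')$ at which $\varphi$ is unramified. Deforming $(C',\Sigma')$ together with the covering gives an isometric embedding of Teichm\"uller spaces. It takes a totally geodesic subvariety $N'$ to a totally geodesic subvariety $N$ of the same dimension.

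\begin{definition}
In this situation $N$ is obtained from $N'$ by a {\em covering construction}. We call $N$ {\em primitive} if this is possible only with $\deg\varphi=1$.
\end{definition}

\subsection{Statement of the results}

Our main result describes all totally geodesic subvarieties other than Teichm\"uller curves.

\begin{theorem}\label{main}
Every totally geodesic subvariety of $\M_{g,m}$ of dimension at least two is obtained by a covering construction from a whole moduli space or from one of four primitive totally geodesic surfaces. There is one such surface for each column of the table
$$
\begin{array}{l|cccc}
\text{reflection group}& I_2(6)& I_2(8)& I_2(10)& F_4\\ \hline
\text{moduli space}& \M_{1,3}&\M_{1,4}&\M_{2,1}&\M_{3,4}\\
\text{stratum}&\Qc(1^3,-1^3)&\Qc(1^4,-1^4)&\Qc(1^5,-1)&\Qc(1^{12},-1^4)
\end{array}
$$
\end{theorem}

The first surface was discovered by McMullen, Mukamel and Wright~\cite{MMW}, and the next two by Eskin, McMullen, Mukamel and Wright~\cite{EMMW}. To our knowledge the fourth has not appeared before. Its equations are given in Section~\ref{sec:exist}.

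\begin{remark}
Wright~\cite{Wri} proved that a totally geodesic complex submanifold of Teichm\"uller space of dimension at least two covers an algebraic subvariety, and that each $\M_{g,m}$ contains finitely many of these subvarieties. Thus Theorem~\ref{main} also classifies such submanifolds. Benirschke and Serv\'an~\cite{BS} treated isometrically embedded Teichm\"uller spaces. Benirschke~\cite{Ben} attached a linear system to the general curve of a totally geodesic subvariety, and used it to bound the dimension and to settle the case of at most two zeros. We also start from a linear system on the general curve.
\end{remark}

\begin{corollary}\label{orbits}
Let $M$ be a ${\rm GL}_2^+(\R)$-orbit closure in a principal stratum $\Qc(1^{4g-4+m},-1^m)$, and suppose that $M$ is not a closed orbit. Then $M$ is obtained by a covering construction from a whole principal stratum or from one of the four $4$-dimensional orbit closures that lie over the surfaces of Theorem~\ref{main}.
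\end{corollary}

In particular, Mirzakhani's conjecture that orbit closures of rank at least three are strata or loci of covers (see~\cite{AW}) holds in the principal strata of quadratic differentials. In rank at least three our argument applies to all $n$.

\begin{theorem}\label{alln}
Consider a stratum of $n$-differentials whose zeros have order less than $n$ and whose marked points are the poles; for instance, the stratum of holomorphic $n$-differentials with simple zeros. Let $M$ be a linear subbundle of rank $p\geq3$ in it. Then there is an integer $k\geq1$ such that a general $(C,w)\in M$ satisfies
$$
w^k=\pi^*w',\qquad \pi:C\to C_0 .
$$
Here $w'$ is an $nk$-differential on $C_0$ whose zeros all have order $k$, and $\pi$ is branched only over the poles of $w'$. The map $w\mapsto w'$ identifies $M$ locally with the whole stratum of $w'$.
\end{theorem}

We do not classify linear subbundles of rank one, nor those of rank two for $n\geq3$.

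\subsection{Strategy of the proof}

The ratios of elements of $W$ define a map $\pi:C\to C_0$. Seen from $C_0$, the form $v$ is multivalued. Its branches span a vector space $U$ of some dimension $r$, on which a finite monodromy group $G$ acts.
\begin{itemize}
\item We show that the periods of $W$ span all the cohomology associated with $U$. The Prym--Tyurin part of this cohomology must have dimension $p$, and its dimension is also given by the Chevalley--Weil formula.
\item For $p\geq3$ the two counts agree only if $r=1$. The case $r=1$ gives covering constructions.
\item For a totally geodesic surface we show that $G$ is a Coxeter group generated by $r+4$ reflections with product $-1$. A count of the zeros of $v$ leaves four groups, and we solve the equations in each case.
\end{itemize}

\paragraph{\bf Plan of the paper.} Section~\ref{sec:per} computes the span of the periods. Section~\ref{sec:three} proves Theorem~\ref{alln}, and proves Theorem~\ref{main} in dimension at least three. Section~\ref{sec:refl} finds the four groups. Section~\ref{sec:four} shows that each of them gives exactly one surface.

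\section{Periods of a linear system of $n$-differentials}\label{sec:per}

\subsection{The Prym--Tyurin part of the tangent space}

For holomorphic differentials with simple zeros, $\PT$ is identified with $H^0(C,\omega_C^{n})$ in~\cite{KSZ}. The same identification works for the strata of Theorem~\ref{alln}. There the elements of $\PT$ are the forms $fv$, where $f$ is a function on $C$ with at most simple poles at the zeros of $w$. The class of $fv$ is the derivative of $[v]$ along the variation $\dot w=nfw$, which is tangent to the stratum and fixes $X$. Hence for these strata
\begin{equation}\label{vert}
\Hc_{\rm rel}=\Hc,\qquad \PT=\ker d\nu .
\end{equation}

\begin{lemma}\label{bound}
Let $M$ be as in Proposition~\ref{crit} or as in Theorem~\ref{alln}. Then $M$ is a linear subbundle of rank $p$, and at a general point
$$
\dim(\Ta\cap\PT)\leq p .
$$
If equality holds, then $T\to\Ta$ is an isomorphism.
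\end{lemma}

\begin{proof}
In the situation of Theorem~\ref{alln} this follows from~\eqref{vert}.

In the situation of Proposition~\ref{crit}, the space $\Ta$ is real and has dimension at most $2p$. It contains the direct sum of $\Ta\cap\PT$ and its conjugate, which gives the last two assertions.

The linearity of the fibers is known (cf.~\cite{BS,Ben}), and we recall the argument. Let $X\in N$ be general and let $Y$ be the closure of the fiber of $M$. It is an algebraic cone of dimension $p$, and $\bar q/|q|\in T_XN$ for nonzero $q\in Y$. Suppose that $q,q'\in Y$ define the same functional on $T_XN$. Then
$$
\|q\|=\int_C q'\,\bar q/|q|\leq\|q'\|,
$$
and symmetrically, so $q=q'$. Thus the linear projection $Y\to T_X^*N$ is injective and finite, hence an isomorphism. Its inverse is holomorphic and homogeneous of degree one, hence linear.
\end{proof}

\subsection{The space of branches}

Let $W$ be a space of $n$-differentials on $X$ of dimension $p\geq2$. The ratios of elements of $W$ generate the function field of a smooth curve $C_0$ of genus $g_0$, and we get a map $\pi:C\to C_0$. We may view $W$ as a space of sections of a line bundle $A$ on $C_0$. It has no base points and maps $C_0$ birationally onto a curve in $\PP^{p-1}$. If $d=\deg A$, then $p\leq d+1$, and $d=1$ exactly when $p=2$.

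The divisor of $w\in W$ is the sum of a fixed divisor and of $\pi^*D_w$, where $D_w\in|A|$. Let $B\subset C_0$ consist of the branch values of $\pi$ and of the images of $\Sigma$ and of the fixed divisor. Let $W^\circ$ be the set of those $w$ for which $D_w$ is reduced and disjoint from $B$.

For $w\in W^\circ$, let $\Ct\to C_0$ be the Galois closure of $\Ch\to C_0$, with group $\Gamma$. The $\Gamma$-translates of $v$ are the {\em branches} of $v$. We regard them both as holomorphic forms on $\Ct$ and as multivalued forms on $C_0$. Let $U$ be their span, let $r=\dim U$, and let $G\subset{\rm GL}(U)$ be the image of $\Gamma$. Put
$$
H=\Hom_\Gamma\big(U,H^1(\Ct,\C)\big).
$$
Evaluation at $v$ embeds $H$ into $\Hc$ compatibly with the Hodge decomposition, and the image contains $[v]$. If $w$ is replaced by a nearby $w'\in W$, all the germs of branches at a point are multiplied by the same function $(w'/w)^{1/n}$. The linear relations between branches do not change, so $H$ is a flat subbundle of $\Hc$ over $W^\circ$.

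Let $g_b\in G$ be the local monodromy at a point $b\in C_0$. Write its eigenvalues as $e^{-2\pi i\beta}$ with $0\leq\beta<1$, and let $\beta_b$ be the sum of the $r$ numbers $\beta$. At the points of $D_w$ the monodromy is the scalar $\rho$. In particular $U$ has no invariants, and the Chevalley--Weil formula reads
\begin{equation}\label{CW}
\dim H^{1,0}=r\Big(g_0-1+d-\frac dn\Big)+\sum_{b\in B}\beta_b .
\end{equation}

The {\em order} of $u\in U$ at $b$ is the leading exponent $e$ of its Puiseux expansion $u=(cz^e+\cdots)\,dz$ in a local coordinate on $C_0$. Let $e_b>-1$ be the smallest order of an element of $U$. It is attained on an eigenvector of $g_b$, so
\begin{equation}\label{eb}
\beta_b\geq-e_b .
\end{equation}
The fixed part of the linear system $U$ on $\Ct$ has degree at most $\deg\omega_{\Ct}$, with equality exactly when $r=1$. By the Riemann--Hurwitz formula this means that
\begin{equation}\label{deg}
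\frac dn+\sum_{b\in B}e_b\leq2g_0-2,\qquad\text{with equality if and only if } r=1 .
\end{equation}

\subsection{The span of the periods}

Along a pencil in $W$ the periods are Euler transforms of the branches. The next statement is thus related to Katz's theory of middle convolution~\cite{Katz}. We prove it directly.

\begin{proposition}\label{span}
As $w$ ranges over a small ball in $W^\circ$, the classes $[v]$ span $H$.
\end{proposition}

\begin{proof}
Elements of $H^*$ are represented by closed chains $\sum\gamma_i\otimes u_i$, where $\gamma_i$ is a path on $C_0$ and $u_i$ is a linear combination of branches along it. The value of such a class on $[v]$ is its period $\sum\int_{\gamma_i}u_i$. Let $K\subset H^*$ be the space of classes whose periods vanish identically on the ball. By analytic continuation, $K$ is invariant under the monodromy of $W^\circ$. We must show that $K=0$.

Take a general pencil $w_\lambda=w_1-\lambda w_0=(t-\lambda)w_0$, where $t:C_0\to\PP^1$ has degree $d$. A large circle in the $\lambda$-plane is homotopic in $W^\circ$ to the loop $e^{i\theta}w_0$. Its monodromy is therefore the scalar $\rho^{\pm1}\neq1$. This circle is a product of meridians around the finitely many values $\tau$ for which $w_\tau\notin W^\circ$. So it suffices to prove that each meridian $\Theta$ acts trivially on $K$.

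Let $a\in K$, and let $\lambda$ be close to $\tau$. The monodromy $\Theta$ is induced by a homeomorphism supported over a small disc in the $t$-line, and this disc retracts to the segment $[\tau,\lambda]$. Hence
$$
(\Theta-1)a=\sum_{i=1}^d\gamma_i\otimes(t-\lambda)^{1/n}u_i ,
$$
where the $\gamma_i$ are the lifts of the segment to $C_0$ and the $u_i$ are combinations of branches of $w_0^{1/n}$. The $u_i$ do not change as $\lambda$ moves along a ray from $\tau$. Use $t$ to regard each $u_i$ as a form on the segment, and expand $\sum_iu_i=\sum_e c_e(t-\tau)^e\,dt$. The class $(\Theta-1)a$ lies in $K$, so
$$
0=\sum_e c_e\,(\lambda-\tau)^{e+1+1/n}\int_0^1y^e(1-y)^{1/n}dy .
$$
Thus all $c_e$ vanish, that is, $\sum_iu_i=0$ on the segment.

It remains to separate the terms. Fix $\lambda$, let $z_i$ be the endpoint of $\gamma_i$, and let $s,s_0$ be the sections of $A$ corresponding to $w_\lambda,w_0$. Trivialize $A$ near each $z_i$, and write $(t-\lambda)^{1/n}u_i=\phi_i\,s^{1/n}ds$. Since $t-\lambda=s/s_0$, the relation $\sum u_i=0$ at $t=\lambda$ becomes
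\begin{equation}\label{sep}
\sum_i\phi_i(z_i)\,s_0(z_i)^{1+1/n}=0 .
\end{equation}
Now perturb $w_0$ and keep $w_\lambda$ fixed. The pencil is general, so its topology does not change. The paths $\gamma_i$ move continuously, while the points $z_i$ and the germs $\phi_i$ stay the same. Hence~\eqref{sep} holds for all $s_0$ in an open subset of $W$.

For general $\lambda$ the linear forms $s_0\mapsto s_0(z_i)$ are pairwise nonproportional, because $W$ defines a birational map. Their powers with exponent $1+1/n$ are branched along distinct hyperplanes, so they are linearly independent. Therefore $\phi_i(z_i)=0$, that is, $u_i$ vanishes at $z_i$. As $\lambda$ was a general point of the ray, $u_i=0$ for all $i$.
\end{proof}

From now on $M$ is as in Lemma~\ref{bound}, with $p\geq2$, and $W$ is its general fiber.

\begin{corollary}\label{key}
The representation $U$ is irreducible, and
$$
T\simeq\Ta=H,\qquad\dim H^{1,0}=p .
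$$
If $M$ is real linear, then $U$ is self-dual.
\end{corollary}

\begin{proof}
Proposition~\ref{span} gives $H\subset\Ta$, so $\dim H^{1,0}\leq p$. On the other hand, for each irreducible summand $U'$ of $U$, the maps $u\mapsto(w'/w)u$ with $w'\in W$ form a $p$-dimensional subspace of $\Hom_\Gamma(U',H^{1,0}(\Ct))$. Hence $U$ is irreducible, $\dim H^{1,0}=p$, and $T\simeq\Ta$ by Lemma~\ref{bound}.

Restrict to a small open subset of $M$ on which the topological type of $\Ct\to C_0$ and the isomorphism class $V$ of $U$ are constant. Write the $V$-isotypic part of $H^1(\Ct,\C)$ as $V\otimes E$. Then $H=\ell\otimes E$ for a line $\ell\subset V$. If $\ell$ took two different values, the constant space $\Ta$ would have a holomorphic part of dimension at least $2p$. So $H$ is constant. It contains all the classes $[v]$, and these span $\Ta$. Thus $\Ta=H$. Finally, if $H$ is real, then $V\simeq\overline V$.
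\end{proof}

\section{Subbundles of rank at least three}\label{sec:three}

\subsection{The branches are proportional}

\begin{proposition}\label{rone}
If $p\geq3$, then $r=1$.
\end{proposition}

\begin{proof}
We have $d\geq2$, so $g_0-1+d-d/n\geq0$. Suppose that $r\geq2$. Corollary~\ref{key} together with \eqref{CW}, \eqref{eb} and \eqref{deg} gives
$$
p>2\Big(g_0-1+d-\frac dn\Big)+\frac dn+2-2g_0=2d-\frac dn\geq\frac{3d}2\geq d+1 .
$$
This contradicts $p\leq d+1$.
\end{proof}

\subsection{The case $r=1$}

Assume that $p\geq2$ and $r=1$. The group $G$ is cyclic and contains $\rho$; let $nk$ be its order. Then $w^k=\pi^*w'$ for an $nk$-differential $w'$ on $C_0$, which has zeros of order $k$ along $D_w$.

\begin{lemma}\label{nozero}
The differential $w'$ has no other zeros, and $W=H^0(C_0,A)$.
\end{lemma}

\begin{proof}
By~\eqref{CW} we have $p\geq g_0-1+d/2$. If $A$ were special, Clifford's theorem would give $p\leq d/2+1$. Then $g_0=2$ and $W$ is the canonical pencil, which is not birational. So $A$ is nonspecial and $p\leq d+1-g_0$. By~\eqref{CW} and~\eqref{deg},
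$$
p=d+1-g_0+\sum_{b\in B}(\beta_b+e_b).
$$
It follows from~\eqref{eb} that $p=d+1-g_0$ and that $e_b=-\beta_b\leq0$ for all $b\in B$.
\end{proof}

No zero or pole of $w'$ has order divisible by $nk$. The period coordinates of the stratum of $w'$ therefore take values in $H$. By Corollary~\ref{key}, the map $w\mapsto w'$ is a local isomorphism from $M$ to this stratum.

\begin{proof}[Proof of Theorem~\ref{alln}]
By Proposition~\ref{rone} and the above, it only remains to locate the branch points. A ramification point of $\pi$ that does not lie over a pole of $w'$ would be a zero of $w$ of order at least $n$. This is excluded.
\end{proof}

\begin{proposition}\label{cover}
A totally geodesic subvariety with $p\geq2$ and $r=1$ is obtained from a whole moduli space by a covering construction.
\end{proposition}

\begin{proof}
Since $U$ is self-dual, $G=\{\pm1\}$. So $w=\pi^*w'$, where $w'$ is a quadratic differential with simple zeros and with simple poles on a set $P$, and $A=\omega_{C_0}^2(P)$. As $w'$ fills an open subset of its stratum, $(C_0,P)$ fills an open subset of $\M_{g_0,|P|}$. The pairs $(g_0,|P|)=(2,0)$ and $(1,2)$ do not occur, because $W$ is birational. Hence $d\geq2g_0+1$, and $A$ is very ample.

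Let $z\in C$ be a marked point or a ramification point of $\pi$; in both cases $z\in Z$. We must show that $b=\pi(z)$ lies in $P$. Suppose not. A general $w'\in W$ vanishing at $b$ still has simple zeros outside $P$, so the periods in $H^*$ are holomorphic near $w'$. Move this zero to a nearby point $b+\varepsilon$. The integral of $v$ from $z$ to a nearby zero of $w$ is then asymptotic to a nonzero multiple of $\varepsilon^{3/2}$. But $T\simeq H$, so this relative period is a linear combination of periods in $H^*$. This is a contradiction.

Finally, the unramified preimages of $P$ are poles of $w$, so they are marked.
\end{proof}

\section{Totally geodesic surfaces and reflection groups}\label{sec:refl}

It remains to treat totally geodesic surfaces with $r\geq2$. Now $n=p=2$ and $C_0=\PP^1$. We choose a coordinate $t$ on $C_0$ such that $\infty$ is a general point, and we write $w=w_\lambda=(t-\lambda)w_0$. Let $Z_0\subset C$ be the set of marked points and fixed zeros.

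\subsection{Local monodromy}

\begin{lemma}\label{local}
Let $b\in B$. If $g_b=1$, then no point of $Z_0$ lies over $b$. Otherwise $(g_b-1)U$ is a line, and this line contains the branches of $v$ at all the points of $Z_0$ over $b$.
\end{lemma}

\begin{proof}
Let $U_b$ be the span of $(g_b-1)U$ and of the branches at the points of $Z_0$ over $b$. For $\lambda$ near $b$ put
$$
J_u(\lambda)=\int_b^\lambda u,\qquad u\in U_b .
$$
If $u$ is a branch at $z\in Z_0$, this is the period of a short path from $z$ to a moving zero. If $u=g_bu'-u'$ for a branch $u'$, it is the period of a short path between two moving zeros. The termwise integration used in Proposition~\ref{span} shows that $J_u\neq0$ for $u\neq0$. So these short paths define $\dim U_b$ independent linear functionals on $T$. Let $T_b\subset T$ be their common kernel.

Let $\lambda$ tend to $b$ along a ray. The short periods tend to zero, so the period vector converges to a vector of $T_b$. Every relative cycle for the limit differential $w_b$ is a limit of relative cycles for $w_\lambda$. Therefore the period coordinates of $w_b$ are fixed linear functions of this limit vector. Now let $X$ vary in a small open subset of $N$. The pairs $(X,cw_b)$ with $c\in\C^*$ form a three-dimensional family in a single stratum. Hence $\dim T_b\geq3$. Since $\dim T=4$, we get $\dim U_b\leq1$. This proves the lemma if $g_b\neq1$.

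If $g_b=1$, the periods in $H^*$ are holomorphic at $\lambda=b$, whereas $J_u$ changes sign when $\lambda$ goes around $b$. Since $T\simeq H$, this forces $U_b=0$.
\end{proof}

\begin{corollary}\label{cox}
The group $G$ is an irreducible finite Coxeter group of rank $r$. Exactly $r+4$ of the elements $g_b$, $b\in B$, are nontrivial. They are reflections, they generate $G$, and their product is $-1$.
\end{corollary}

\begin{proof}
The representation $U$ is irreducible and self-dual, so the unique nontrivial eigenvalue of $g_b\neq1$ is $-1$. The invariant bilinear form is nonzero on the corresponding eigenline. It is therefore symmetric, and $U$ is defined over $\R$. The monodromy at $\lambda$ is $-1$, which gives the product relation and shows that the $g_b$ generate $G$. If there are $s$ reflections, then~\eqref{CW} reads $2=-r/2+s/2$.
\end{proof}

From now on $B$ denotes the set of these $r+4$ points. We call a nonzero vector of $(g_b-1)U$ a {\em root} of $g_b$.

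\begin{lemma}\label{mono}
The group $G$ does not act by signed permutations in any basis of $U$. In particular it is not of type $B_r$ or $D_r$.
\end{lemma}

\begin{proof}
Suppose that $u_1,\dots,u_r$ is such a basis. By irreducibility $G$ permutes the lines $\C u_i$ transitively. So the $u_i^2$ are the branches of a quadratic differential $q$ on a connected covering $Y\to\PP^1$ of degree $r$. Let $\gamma$ be the genus of $Y$. By the Riemann--Hurwitz formula, $2\gamma-2+2r$ of the reflections $g_b$ are signed transpositions. The remaining $s=6-r-2\gamma$ change the sign of one $u_i$.

The differential $q$ vanishes at the $r$ points over $\lambda$. Its poles are simple, and there is at most one for each sign change. Thus $4\gamma-4\geq r-s$, that is, $\gamma\geq r-1$. Together with $s\geq0$ this gives $r=2$, $\gamma=1$ and $s=2$. The divisor of $q$ is then the fiber over $\lambda$ minus two points that lie over distinct points of $B$. This is impossible, since the fibers of a double covering $Y\to\PP^1$ of genus one form a complete linear system.
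\end{proof}

\subsection{Zeros of the branches}

\begin{lemma}\label{orders}
The branches of $v$ have the following property.
\begin{itemize}
\item[$(*)$] Every branch $u$ has order $1/2$ at $\lambda$, order $-1/2$ at the points $b\in B$ where $g_bu\neq u$, and order $0$ at all other points.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u$ be the branch at a point $z\in C$ over $b\neq\lambda$, and suppose first that $u$ is not a root of $g_b$. By Lemma~\ref{local}, $w$ has neither a zero nor a pole at $z$. If $j$ is the ramification index of $\pi$ at $z$ and $e$ is the order of $u$, this means that $j(e+1)=1$. If $g_bu=u$, then $e$ is an integer, so $e=0$. Otherwise $g_bu\neq\pm u$, so $j\geq2$. As $2e$ is an integer, $e=-1/2$.

At least one branch satisfies $g_bu\neq\pm u$. Indeed, suppose that each branch were parallel or perpendicular to the root of $g_b$. Some branch would be a root, so the branches would form an orthogonal system of lines. This contradicts Lemma~\ref{mono}. For a branch with $g_bu\neq\pm u$, the root $u-g_bu$ has order $-1/2$.
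\end{proof}

Let $C_*$ be the curve with function field $\C(t,w/dt^2)$. Then $w$ is the pull-back of a quadratic differential $w_*$ under a map $C\to C_*$. By $(*)$, the zeros of $w_*$ are simple and form the fiber over $\lambda$. Its poles are the points over $B$ at which the branch is a root. By Lemma~\ref{local}, the marked points of $C$ and the ramification points of $C\to C_*$ lie over these poles.

We conclude that $N$ is obtained by a covering construction from the surface swept out by the curves $C_*$ with their poles marked. The latter surface is totally geodesic by Proposition~\ref{crit}. It is primitive, because $t$ and $w/dt^2$ descend along any covering along which $W$ descends. {\em We assume from now on that $C=C_*$.}

\subsection{The list of groups}

\begin{proposition}\label{list}
One of the following holds.
\begin{enumerate}
\item $G=I_2(2k)$ with $k\in\{3,4,5\}$. The vector $v$ is fixed by a reflection, and exactly $k$ of the six $g_b$ are conjugate to this reflection.
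\item $G$ is of type $F_4$. The vector $v$ is proportional to a root, and each conjugacy class of reflections contains four of the $g_b$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\theta_b$ be the proportion of branches that are moved by $g_b$. It is also the proportion of conjugates of $g_b$ that move $v$. By the Riemann--Hurwitz formula on $\Ct$, the average orders of the branches at the points of $\PP^1$ add up to $-2$. So $(*)$ gives
\begin{equation}\label{five}
\sum_{b\in B}\theta_b=5 .
\end{equation}
Since $-1\in G$, Lemma~\ref{mono} leaves the types $E_7$, $E_8$, $H_3$, $H_4$, $F_4$, and $I_2(2k)$ with $k\geq3$. Recall that the reflections fixing $v$ are those of a proper parabolic subgroup.

The groups $E_7,E_8,H_3,H_4$ have one class of reflections, of size $63,120,15,60$ respectively. By~\eqref{five}, the number of reflections moving $v$ would be
$$
315/11,\qquad 50,\qquad 75/7,\qquad 75/2 .
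$$
Only the second is an integer. In that case $70$ reflections would fix $v$, but a proper parabolic subgroup of $E_8$ has at most $63$.

The group $I_2(2k)$ has two classes of $k$ reflections, and at most one reflection fixes $v$. By~\eqref{five} there is such a reflection. If $j$ of the $g_b$ are conjugate to it, then $6-j/k=5$, so $j=k$. Both classes are needed to generate $G$, hence $k\leq5$.

The short roots of $F_4$ form three orthogonal frames. Short reflections act on the set of these frames as transpositions, while long reflections and $-1$ act trivially. A connected simple triple covering of $\PP^1$ has at least four branch points. So at least four of the $g_b$ are short, and symmetrically at least four are long. Each class has $12$ reflections, and~\eqref{five} shows that $v$ is fixed by $9$ reflections. Its stabilizer is therefore of type $B_3$ or $C_3$, which means that $v$ is proportional to a root.
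\end{proof}

We can now identify the strata. The number of zeros of $w$ is the number of lines in the orbit of $v$. The number of poles is the number of points $b\in B$ for which a root of $g_b$ lies on one of these lines.

For $F_4$ these numbers are $12$ and $4$. For $I_2(2k)$ there are $k$ zeros. A root of $g_b$ is fixed by the reflection $-g_b$, which is conjugate to $g_b$ exactly when $k$ is even. So there are $3,4,1$ poles for $k=3,4,5$. This agrees with the table of Theorem~\ref{main}.

\section{The four surfaces}\label{sec:four}

In all four cases $G$ has two classes of reflections. Let $S(t)$ and $L(t)$ be polynomials whose simple roots are the corresponding two parts of $B$. We determine $v$ by evaluating the invariant polynomials of $G$ on its branches.

\subsection{The dihedral groups}

Primitive totally geodesic surfaces in $\M_{1,3}$, $\M_{1,4}$ and $\M_{2,1}$ are constructed in~\cite{MMW,EMMW}. By Section~\ref{sec:refl} their groups must be $I_2(6)$, $I_2(8)$ and $I_2(10)$. So only uniqueness needs a proof.

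\begin{proposition}
For each $k\in\{3,4,5\}$ there is at most one primitive totally geodesic surface with group $I_2(2k)$.
\end{proposition}

\begin{proof}
Let $S$ correspond to the class of the reflection fixing $v$, so that $\deg S=k$ and $\deg L=6-k$. Decompose $v$ into eigenvectors of the rotations:
$$
v=(y_+-y_-)\sqrt{\frac{t-\lambda}{SL}}\;dt .
$$
By $(*)$, the algebraic functions $y_\pm$ are finite on $\C$ and are $O(t^{1/2})$ at infinity. Hence the invariants $\ell=y_+y_-$ and $(y_+^k\pm y_-^k)^2$ are polynomials, of degrees at most $1$ and $k$.

Up to a constant, $y_+^k-y_-^k$ is the product of the conjugates of $y_+-y_-$, taken up to sign. It vanishes at the roots of $S$, so we may normalize $(y_+^k-y_-^k)^2=S$. The function $y_+^k+y_-^k$ changes sign exactly around the roots of $L$. Therefore
$$
S+4\ell^k=LR^2
$$
for a polynomial $R$ of degree at most $k-3$.

The binary forms $(\ell,L,R)$ of degrees $1$, $6-k$, $k-3$ determine $C$ and $W$. They range over a vector space of dimension $7$. The group ${\rm GL}_2(\C)$ and the rescalings $(L,R)\mapsto(c^2L,R/c)$ act on our triples with finite stabilizers, and they do not change $(C,W)$. So all surfaces with group $I_2(2k)$ lie in the closure of the image of one irreducible two-dimensional family.
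\end{proof}

\subsection{Invariants of $F_4$}

We regard the roots as linear forms in $x=(x_1,\dots,x_4)$. The short roots are $\pm x_i$ and $(\pm x_1\pm x_2\pm x_3\pm x_4)/2$, and the long roots are $\pm x_i\pm x_j$. Let $\sigma_1,\sigma_2,\sigma_3$ be the first elementary symmetric functions of the $x_i^2$. Put
\begin{gather*}
\varpi=x_1x_2x_3x_4,\qquad \mu=\sigma_1^2-4\sigma_2,\\
(\xi_1,\xi_2,\xi_3)=(-2\mu,\ \mu+24\varpi,\ \mu-24\varpi),\\
\eta_1=12(x_1^2x_2^2+x_3^2x_4^2)-4\sigma_2 ,
\end{gather*}
and define $\eta_2,\eta_3$ in the same way from the other two pairings of the indices. Both triples have sum zero. Up to constants, the differences $\xi_i-\xi_j$ are the products of the roots in the three short frames, and the $\eta_i-\eta_j$ are the products for the three long frames. Short reflections transpose two of the $\xi_i$ and fix the $\eta_i$; long reflections do the opposite.

The involution
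$$
\vartheta(x)=(x_1+x_2,\ x_1-x_2,\ x_3+x_4,\ x_3-x_4)/\sqrt2
$$
exchanges the directions of long and short roots. It preserves $\sigma_1$ and exchanges the triples $\{\xi_i\}$ and $\{-\eta_i\}$.

Define invariants by $I_2=\sigma_1$, $I_6=\sigma_1^3-8\sigma_1\sigma_2+48\sigma_3$ and
$$
\prod(z-\xi_i)=z^3+3I_8z+I_{12},\qquad\prod(z-\eta_i)=z^3+3I_8'z+I_{12}' .
$$
Using the resolvent cubic of $\prod(z-x_i^2)$, we find
\begin{align*}
I_8&=-\mu^2-192\varpi^2,\qquad\qquad I_{12}=2\mu^3-1152\mu\varpi^2,\\
I_8'&=48\sigma_1\sigma_3-16\sigma_2^2-192\varpi^2,\\
I_{12}'&=576\sigma_2(\sigma_1\sigma_3-4\varpi^2)-128\sigma_2^3-1728(\sigma_3^2+\mu\varpi^2).
\end{align*}
Expanding these expressions gives
\begin{equation}\label{rel}
I_8'-I_8=I_2I_6,\qquad 4(I_{12}'-I_{12})=I_2^6+6I_2^2(I_8+I_8')-3I_6^2 .
\end{equation}
Eliminating $I_6$, we obtain a form of the classical equation of the Igusa quartic:
\begin{equation}\label{igusa}
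I_2^8+6I_2^4(I_8+I_8')+4I_2^2(I_{12}-I_{12}')=3(I_8-I_8')^2 .
\end{equation}
The only common zero of $I_2,I_6,I_8,I_{12}$ is the origin, and the product of their degrees is the order $1152$ of the group. Hence they identify $\C^4/W(F_4)$ with $\C^4$.

We also need the classical covariants of a quartic polynomial $S$:
$$
h_S=\frac{SS''}{12}-\frac{S'^2}{16},\qquad j_S=\frac{S'h_S-Sh_S'}2 .
$$
They have degrees at most $4$ and $6$, and $S^2$ divides $j_S^2+4h_S^3$. At a root of $S$ the cubic $z^3+3h_Sz+j_S$ has the double root $-S'/4$ and the third root $S'/2$. For the pencil
\begin{equation}\label{pencil}
S_a=3t^4-8at^3+6t^2-1
\end{equation}
one has
\begin{equation}\label{syz}
\begin{gathered}
h_{S_a}=(3-4a^2)t^4+4at^3-6t^2+4at-1,\qquad tS_a'-3S_a=3(t^2-1)^2,\\
j_{S_a}^2+4h_{S_a}^3=4(1-a^2)S_a^3 .
\end{gathered}
\end{equation}

\subsection{Uniqueness for $F_4$}

Using $\vartheta$, we may assume that $v$ is a short root. Let $S$ and $L$ correspond to the short and the long reflections; both have degree four. The four branches in the frame of $v$ can be written as
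\begin{equation}\label{branches}
x_i(t)\sqrt{\frac{t-\lambda}{SL}}\;dt,\qquad i=1,\dots,4 .
\end{equation}
By $(*)$, the vector $x(t)$ is finite on $\C$ and is $O(t^{3/2})$ at infinity. So $I_k(x(t))$ is a polynomial of degree at most $3k/2$.

\begin{proposition}\label{uniq}
After a M\"obius transformation of $t$ and a rescaling of $S$, $L$ and $x$, we have $S=S_{a_1}$, $L=S_{a_2}$ and
\begin{equation}\label{sol}
\begin{gathered}
4I_2^2=SL'-LS'=24(a_2-a_1)(t^3-t)^2,\\
I_8=L^2h_S,\quad I_{12}=L^3j_S,\qquad I_8'=S^2h_L,\quad I_{12}'=S^3j_L .
\end{gathered}
\end{equation}
Hence there is at most one primitive totally geodesic surface of type $F_4$.
\end{proposition}

\begin{proof}
At $b\in B$, every linear form in $x(t)$ that is fixed by $g_b$ vanishes to order at least $1/2$, while the root of $g_b$ does not vanish. Up to the action of $G$, the vector $x(b)$ is therefore a nonzero multiple of $(1,0,0,0)$ if $S(b)=0$, and of $(1,1,0,0)$ if $L(b)=0$. This has the following consequences.
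\begin{itemize}
\item At a root of $S$ the $\eta_i$ vanish to order at least $1$. Two of the $\xi_i$ take the value $I_2^2\neq0$, and their difference has order at least $3/2$.
\item At a root of $L$ the $\xi_i$ vanish to order at least $1$. Two of the $\eta_i$ take the value $-I_2^2\neq0$, and their difference has order at least $3/2$.
\end{itemize}
Thus $I_8=L^2h$ and $I_{12}=L^3j$, where $\deg h\leq4$, $\deg j\leq6$, and $j^2+4h^3$ is a nonzero constant multiple of $S^3$. Neither $h$ nor $j$ vanishes at a root of $S$, so $h$ and $j$ are coprime. Since $\infty$ is a general point, $\deg j=6$. Differentiating $(j^2+4h^3)/S^3$ gives
$$
j\,(2Sj'-3S'j)=12h^2\,(S'h-Sh').
$$
The nonzero polynomial $S'h-Sh'$ has degree at most $6$, so it is a constant multiple of $j$. We rescale $x$ so that $S'h-Sh'=2j$.

At a root of $S$ we have $h=-\alpha^2$ and $j=2\alpha^3$, where $\alpha$ is the double root of $z^3+3hz+j$. It follows that $\alpha=-S'/4$. Hence $h=h_S+cS$ for a constant $c$, and $j=j_S$. Now $S^2$ divides $h^3-h_S^3$, so $c=0$.

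The same argument gives $I_8'=\kappa^2S^2h_L$ and $I_{12}'=\kappa^3S^3j_L$ for a constant $\kappa$. Therefore $I_2^2=-LS'/4$ at the roots of $S$, and $I_2^2=\kappa SL'/4$ at the roots of $L$. By partial fractions,
$$
\frac{4I_2^2}{SL}=\kappa\frac{L'}L-\frac{S'}S .
$$
The left side is $O(t^{-2})$, so $\kappa=1$.

We have shown that the Wronskian $SL'-LS'$ is a square. So the map $S/L$ of degree four has three ramification points, each of index three, and their images are distinct. Such a map is unique up to M\"obius transformations of the source and the target. Indeed, put the three points at $0,\infty,1$ and write the map as $t^3(t-c)/(t-c')$. Ramification at $1$ requires $c+2c'=3$ and $cc'=1$, and the only solution with $c\neq c'$ is $(2,1/2)$.

By~\eqref{syz} the pencil~\eqref{pencil} has a square Wronskian, so we may assume that $S$ and $L$ belong to it. The formulas obtained above are covariant, and this proves~\eqref{sol}. They determine $(C,W)$ in terms of the two parameters $a_1,a_2$.
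\end{proof}

\subsection{Existence for $F_4$}\label{sec:exist}

Let $a_1\neq a_2$ be different from $\pm1$, and put $S=S_{a_1}$, $L=S_{a_2}$. Then $SL$ has eight simple roots. Define polynomials $I_2,I_8,I_{12},I_8',I_{12}'$ in $t$ by~\eqref{sol}.

\begin{lemma}
These polynomials satisfy~\eqref{igusa}.
\end{lemma}

\begin{proof}
Fix a general $t$. By~\eqref{pencil} and~\eqref{syz}, both $1/S_a$ and $a/S_a$ are affine functions of $y=S_a'/(4S_a)$. So $h=h_{S_a}/S_a^2$ and $j=j_{S_a}/S_a^3$ are polynomials in $y$ whose coefficients do not depend on $a$. Their leading terms are $-y^2$ and $-2y^3$, as one sees at $S_a=0$. By~\eqref{syz}, $j^2+4h^3$ has degree at most three in $y$. After a translation of $y$, this forces
$$
h=c-y^2,\qquad j=-2y^3+3cy+c' .
$$
Let $y_1,y_2$ be the values of $y$ at $a_1,a_2$, so that $I_2^2/(SL)=y_2-y_1$. Dividing~\eqref{igusa} by $S^4L^4(y_2-y_1)^2$ turns it into
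$$
(y_2-y_1)^2+6(2c-y_1^2-y_2^2)+8(y_1^2+y_1y_2+y_2^2)-12c=3(y_1+y_2)^2,
$$
which is an identity.
\end{proof}

By~\eqref{igusa}, the quotient $I_6=(I_8'-I_8)/I_2$ is a polynomial. So $(I_2,I_6,I_8,I_{12})$ defines a polynomial curve in $\C^4/W(F_4)$. Let $x(t)$ be its multivalued lift to $\C^4$. By~\eqref{rel}, the invariants $I_8'$ and $I_{12}'$ of $x(t)$ are the polynomials prescribed in~\eqref{sol}.

\begin{lemma}\label{check}
The forms~\eqref{branches} have monodromy group $W(F_4)$. The local monodromy is a short reflection at the roots of $S$, a long reflection at the roots of $L$, and $-1$ at $\lambda$; elsewhere it is trivial. The forms corresponding to the short roots satisfy $(*)$.
\end{lemma}

\begin{proof}
By~\eqref{syz}, the discriminants of the triples $\xi$ and $\eta$ are nonzero multiples of $S^3L^6$ and $S^6L^3$. So $x(t)$ lies on no mirror when $SL\neq0$. The vector $t^{-3/2}x(t)$ has a finite limit at infinity, which also lies on no mirror. This gives the required local behavior away from the roots of $SL$.

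Let $S(b)=0$. At $b$ all the $\eta_i$ vanish, so three of the $x_i^2$ are equal. Also, two of the $\xi_i$ take the value $-LS'/4=I_2^2\neq0$. After applying an element of $W(F_4)$, we have $\varpi=0$ and $\mu=\sigma_1^2$ at $b$. Up to order and scaling, $(x_i^2)$ is then $(1,0,0,0)$ or $(0,1,1,1)$. The second vector has $\mu=-3$ and $\sigma_1^2=9$, so we are in the first case.

Each difference $\eta_i-\eta_j$ has order at least one at $b$, and their product has order three. So the differences of $x_2^2,x_3^2,x_4^2$ have order exactly one. The product $x_2^2x_3^2x_4^2$ has order three, by the discriminant of $\xi$. If one of its factors had order less than one, all three would. So each factor has order exactly one.

Thus the functions $x_i^2/(t-b)$, $i=2,3,4$, have distinct nonzero limits. It follows that the monodromy of $x$ at $b$ is ${\rm diag}(1,-1,-1,-1)$, and that every root vanishing at $x(b)$ vanishes to order exactly $1/2$. After division by $\sqrt{SL}$ the monodromy becomes a short reflection, and the orders are those of $(*)$. The substitution $x\mapsto e^{\pi i/4}\vartheta(x)$ exchanges $S$ and $L$ in~\eqref{sol}, and gives the corresponding statements at the roots of $L$.

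It remains to find the monodromy group $G$. The cubic $z^3+3h_Sz+j_S$ is irreducible over $\C(t)$. Otherwise it would have a polynomial root of degree at most two. This root would be equal to the simple root $S'/2$ at the four zeros of $S$, which is impossible since $\deg S'=3$. The same holds for $L$. So $G$ maps onto the group $\mathfrak S_3\times\mathfrak S_3$ of permutations of the two triples.

The kernel of $W(F_4)/\{\pm1\}\to\mathfrak S_3\times\mathfrak S_3$ is the irreducible module ${\mathbb F}_2^2\otimes{\mathbb F}_2^2$, and $-1\in G$. If $G\neq W(F_4)$, then $G/\{\pm1\}\simeq\mathfrak S_3\times\mathfrak S_3$. In that case the short reflections of $G$ commute with the long ones up to sign, and hence they commute. So $G$ is of type $A_2\times A_2$. This contradicts $-1\in G$.
\end{proof}

Let $C$ be the curve with function field $\C(t,x_1^2)$, and put
\begin{equation}\label{w}
w=c\;\frac{x_1^2\,(t-\lambda)}{S_{a_1}S_{a_2}}\;dt^2,\qquad c\in\C^* .
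\end{equation}
By Lemma~\ref{check}, $C$ has degree $12$ over the $t$-line, and $w$ has twelve simple zeros and four simple poles. So $C$ has genus three. We mark the poles. The last step is a dimension count of the kind used in~\cite{MMW,EMMW}.

\begin{theorem}
The closure $M$ of the family~\eqref{w} in $\Qc(1^{12},-1^4)$ is a real linear subvariety of dimension four. The closure of its image in $\M_{3,4}$ is a primitive totally geodesic surface.
\end{theorem}

\begin{proof}
In this stratum $\Hc_{\rm rel}=\Hc$. The period vector $[v]$ lies in the subspace $H$ of Section~\ref{sec:per}. Here $U$ is the reflection representation and $v$ corresponds to a root. So $H$ is real, and it is locally constant along the family. By~\eqref{CW},
$$
\dim H^{1,0}=-\tfrac42+\tfrac82=2,
$$
and therefore $\dim H=4$.

The map that sends $(a_1,a_2,\lambda,c)$ to the point $(C,w)$ of the stratum has discrete fibers. Indeed, along a fiber the pencil $W=(w/v)\,H^{1,0}$ is locally constant. It determines $t$ up to a M\"obius transformation, together with the branch divisors $S$ and $L$. Only finitely many M\"obius transformations preserve the pencil~\eqref{pencil}, since they must permute the roots $0,\pm1$ of its Wronskian.

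So the family has dimension four, and locally it is open in $H$. Hence $M$ is real linear. By~\eqref{vert} its image in $\M_{3,4}$ has dimension $4-2=2$, so the closure of the image is totally geodesic by Proposition~\ref{crit}. It is primitive because $t$ and $w/dt^2$ generate the function field of $C$.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\begin{proof}[Proof of Corollary~\ref{orbits}]
In a principal stratum $T=\Ta$, and this space is a real Hodge substructure of $\Hc$ by~\cite{Fil2}. So $\dim M=2p$, where $p=\dim(T\cap\PT)$. Here $p\geq2$, because $M$ is not a closed orbit. By~\eqref{vert} the image $\nu(M)$ has dimension $p$. Its closure is totally geodesic by Proposition~\ref{crit}, and Sections~\ref{sec:three}--\ref{sec:four} describe $M$.
\end{proof}

\end{document}
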